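\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]

\begin{document}

\title{Nearly Complete Ruzsa--Szemer\'edi Graphs\\ with Behrend-Type Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct graphs on $n$ vertices with $(1-o(1))\binom n2$ edges that split into induced matchings of size $n/\exp((\log n)^{2/3+o(1)})$. The construction of Alon, Moitra and Sudakov gives size $n^{1-O(1/\log\log n)}$. As an application we improve the bound of Fox and Loh in the Erd\H os--Rothschild problem: a graph can have $(1-o(1))n^2/4$ edges, each in at least one and at most $\exp((\log n)^{2/3+o(1)})$ triangles. Both results come from a statement about progressions. After deleting $o(N)$ of the first $N$ integers, the rest can be coloured with $\exp((\log N)^{2/3+o(1)})$ colours so that the average of any two distinct numbers of the same colour is a deleted number.
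\end{abstract}

\section{Introduction}

A matching $M$ in a graph $G$ is {\bf induced} if the vertices covered by $M$ span no other edge of $G$. We call $G$ a {\bf Ruzsa--Szemer\'edi graph} with {\bf matching size} $r$ if its edge set can be partitioned into induced matchings with $r$ edges each. If edges or vertices are deleted from $G$, then what remains of an induced matching is still induced. Logarithms are natural unless a base is shown. For $n\geq3$ and $0<\eta\leq1/2$ we put
$$\Lambda(n,\eta)=(\log n)^{2/3}\Bigl(\log\frac{\log n}{\eta}\Bigr)^{1/3}.$$

Ruzsa--Szemer\'edi graphs are the standard source of lower bounds for the triangle removal lemma. By that lemma, such a graph with $\Omega(n^2)$ edges has $r=o(n)$ (\cite{RS}, \cite{Fox}). In the other direction, Ruzsa and Szemer\'edi used the progression-free sets of Behrend \cite{Beh} to obtain $r=n/\exp(O(\sqrt{\log n}))$. Their graphs have density tending to zero. Examples of positive density with $r=n^{1-o(1)}$ came only with the work of Fox and Loh \cite{FL} and of Alon, Moitra and Sudakov \cite{AMS}.

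\begin{theorem}[Alon, Moitra, Sudakov]\label{ams}
There are Ruzsa--Szemer\'edi graphs with $n$ vertices, $(1-o(1))\binom n2$ edges and matching size $n^{1-O(1/\log\log n)}$.
\end{theorem}

The loss $n^{O(1/\log\log n)}$ is almost a power of $n$, and to our knowledge nothing better was known for any fixed positive density. We show that a loss of Behrend type is enough, even when the density tends to one.

\begin{theorem}[Nearly Complete Ruzsa--Szemer\'edi Graphs]\label{main}
There is an absolute constant $C$ such that for every $n\geq3$ and $0<\eta\leq1/2$ there is a Ruzsa--Szemer\'edi graph with $n$ vertices, at least $(1-\eta)\binom n2$ edges and matching size
$$r\geq n\exp(-C\Lambda(n,\eta)).$$
\end{theorem}

With $\eta=1/\log n$ this gives $r\geq n\exp(-O((\log n)^{2/3}(\log\log n)^{1/3}))$. With $\eta=n^{-\delta}$, where $0<\delta<1$ is fixed and $n$ is large, it gives $r\geq n^{1-\epsilon}$ with $\epsilon=O(\delta^{1/3})$. In \cite{AMS} the number $\delta$ is exponentially small in $1/\epsilon$. A polynomial relation is the correct form: every vertex that is not isolated has at least $r-1$ non-neighbours, so $r=O(n^{1-\delta})$.

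We derive Theorem \ref{main} from an arithmetic statement. A colouring of a set $S$ of integers is {\bf midpoint avoiding} if for all distinct $x,y\in S$ of the same colour, $(x+y)/2$ is an integer that does not belong to $S$. Behrend's construction keeps the midpoints of a colour class out of that class. Here they must stay out of all the classes.

\begin{theorem}[Midpoint Avoiding Colourings]\label{mid}
For every $N\geq3$ and $0<\eta\leq1/2$ there is a random set $S\subseteq\{0,1,\dots,N-1\}$ such that
\begin{enumerate}
\item $\mathbb P(x\notin S)\leq\eta$ for every $0\leq x<N$, and
\item $S$ always has a midpoint avoiding colouring with at most $\exp(33\Lambda(N,\eta))$ colours.
\end{enumerate}
In particular there is a set of size at least $(1-\eta)N$ with such a colouring.
\end{theorem}

We will use two elementary properties of $\Lambda=\Lambda(n,\eta)$. First, $\Lambda$ is bounded below by a positive constant, it increases with $n$, and $\Lambda(2n,\eta/4)=O(\Lambda)$. Second, $\Lambda\geq\min(\log n,\log(1/\eta))$, so
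\begin{equation}\label{either}
n\leq e^{\Lambda}\qquad\hbox{or}\qquad 1/\eta\leq e^{\Lambda}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main} from Theorem \ref{mid}]
If $n=3$ or $n\leq e^\Lambda$, take the complete graph and $r=1$. By (\ref{either}) we may therefore assume that $n\geq4$ and $1/\eta\leq e^\Lambda$.

Apply Theorem \ref{mid} with $2n$ and $\eta/4$. By linearity of expectation we can fix $S$ so that at most $\frac\eta4\binom n2$ pairs $0\leq a<b<n$ have $a+b\notin S$. The set $S$ has a midpoint avoiding colouring with $q=\exp(O(\Lambda))$ colours. Partition $\{0,\dots,n-1\}$ into at most $5/\eta$ blocks of size at most $\lceil\eta n/4\rceil$. At most $\eta n^2/8\leq\frac\eta3\binom n2$ pairs lie inside blocks. Join $a$ and $b$ if they are in different blocks and $a+b\in S$.

Group the edges $\{a,b\}$, $a<b$, according to the block of $a$, the block of $b$, the difference $b-a$ and the colour of $a+b$. The number of groups is $t\leq25nq/\eta^2$. Let $\{a,b\}$ and $\{a',b'\}$ be distinct edges in the same group. Since $b-a=b'-a'$, the four vertices are distinct, and so are the sums $x=a+b$ and $y=a'+b'$. The pairs $\{a,a'\}$ and $\{b,b'\}$ lie inside blocks, so they are not edges. The other two pairs are not edges either, because
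$$a+b'=a'+b=(x+y)/2\notin S.$$
Thus every group is an induced matching.

Let $r=\lceil\frac{\eta}{3t}\binom n2\rceil$. Cut each group into pieces of size $r$ and delete the leftover edges. There are at most $t(r-1)\leq\frac\eta3\binom n2$ of these. At least $(1-\eta)\binom n2$ edges remain, and $r\geq\eta^3(n-1)/(150q)\geq n\exp(-O(\Lambda))$.
\end{proof}

Szegedy \cite{Sz} showed that the deletion in the removal lemma can be made to respect the symmetries of the graph. For Cayley graphs this turns it into a statement about subsets of groups. Our examples can be given the same symmetry.

\bigskip

\noindent{\bf Example 1.} Let $N$ be odd, and let $S_1,\dots,S_q$ be the colour classes of a midpoint avoiding colouring of $S\subseteq\{0,\dots,N-1\}$. Regard $S$ as a subset of $\mathbb Z_N$. The bipartite Cayley graph ${\rm Cy}(\mathbb Z_N,S)$ has two copies of $\mathbb Z_N$ as its vertex classes, and $(a,b)$ is an edge if $a-b\in S$. Its $N|S|$ edges are partitioned by the $qN$ matchings
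$$M_{i,g}=\{(g+x/2,\ g-x/2)~:~x\in S_i\},\qquad 1\leq i\leq q,\quad g\in\mathbb Z_N,$$
where division by $2$ is in $\mathbb Z_N$. For distinct $x,y\in S_i$ the difference $(g+x/2)-(g-y/2)$ is the residue of the integer $(x+y)/2$, which is not in $S$. Hence each $M_{i,g}$ is induced. Both the graph and the partition are invariant under the translations $(a,b)\mapsto(a+h,b+h)$.

\bigskip

Theorem \ref{mid} is proved in the next section. In the last section we apply Example 1 to two further problems.

\section{Spheres on Many Scales}

Behrend's idea is that the midpoint of two points of a sphere lies strictly inside it. The additional idea in \cite{FL} and \cite{AMS} is concentration of measure: in high dimension, one thin shell contains almost everything, so its interior can be deleted. A single shell only deals with pairs whose distance is large compared with a threshold set by its thickness. This is what limits Theorem \ref{ams}.

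We use a separate family of small random spheres for each dyadic range of distances. Almost every point is close to the surface of a sphere in each family, and almost no point is deep inside one. In dimension $d$ each scale contributes a factor $2^d$ to the number of lattice points, but only about $e^{\sqrt d}$ to the number of colours. The saving arises because a colour only has to distinguish a sphere from its neighbours.

Partitioning Euclidean space by random balls is a known tool in metric embeddings \cite{CCGGP}. Unions of many randomly centred shells were used by Green \cite{Green} for van der Waerden numbers.

\begin{lemma}[One Scale Lemma]\label{scale}
Let $K\geq1$, $d\geq4K$ and $b>0$, and let $X\subseteq\mathbb R^d$ be finite. There is a random subset $Y\subseteq X$, together with a colouring of $Y$ with at most $\exp(10\sqrt{Kd})$ colours, such that
\begin{enumerate}
\item $\mathbb P(x\notin Y)\leq3e^{-K}$ for every $x\in X$, and
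\item if $x,y\in Y$ have the same colour and $b/2<\|x-y\|\leq b$, then $(x+y)/2\notin Y$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put
$$R=\frac b8\sqrt{\frac dK},\qquad \rho=\sqrt{R^2-\frac{b^2}{16}}=R\sqrt{1-\frac{4K}d},\qquad H=\lfloor\exp(10\sqrt{Kd})\rfloor.$$
Let $P$ be a homogeneous Poisson process in $\mathbb R^d$ for which a ball of radius $R$ contains $K$ points on average. Give the points of $P$ independent uniform labels from $\{1,\dots,H\}$. For $x\in X$ let $c(x)$ be the point of $P$ nearest to $x$, which is almost surely unique. We put $x$ into $Y$ if
\begin{enumerate}
\item[(a)] $\|x-c(x)\|\leq R$,
\item[(b)] $\|x-c(x)\|>\rho$, and
\item[(c)] no other point of $P$ within distance $R+b$ of $x$ has the same label as $c(x)$.
\end{enumerate}
The colour of $x\in Y$ is the label of $c(x)$.

Condition (a) fails with probability $e^{-K}$. The probability that (b) fails is at most the expected number of points of $P$ in a ball of radius $\rho$, which is
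$$K(1-4K/d)^{d/2}\leq Ke^{-2K}\leq e^{-K}.$$
The expected number of points within distance $R+b$ of $x$ is
$$K(1+b/R)^d\leq K\exp(bd/R)=K\exp(8\sqrt{Kd}).$$
Given the positions of the points, each one other than $c(x)$ has the label of $c(x)$ with probability $1/H$. Since $\sqrt{Kd}\geq2K$, we have $H\geq\frac12e^{4K}\exp(8\sqrt{Kd})$. Hence (c) fails with probability at most $2Ke^{-4K}\leq e^{-K}$. This proves the first claim.

Now let $x,y\in Y$ have the same colour, with $b/2<\|x-y\|\leq b$. By (a), the point $c(y)$ is within distance $R+b$ of $x$. It has the same label as $c(x)$, so (c) gives $c(y)=c(x)$. Call this point $c$, and let $z=(x+y)/2$. By the parallelogram law,
$$\|z-c\|^2=\frac{\|x-c\|^2+\|y-c\|^2}2-\frac{\|x-y\|^2}4<R^2-\frac{b^2}{16}=\rho^2.$$
So either $z\notin X$ or $z$ violates (b). In both cases $z\notin Y$.
\end{proof}

The next lemma makes the midpoints integral and disposes of very short distances.

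\begin{lemma}\label{sep}
Every finite $X\subseteq\mathbb Z^d$ has a colouring with at most $e^{2d}$ colours in which distinct points $x,y$ of the same colour satisfy $x-y\in2\mathbb Z^d$ and $\|x-y\|>\sqrt d$.
\end{lemma}

\begin{proof}
Let $D$ be the number of $v\in\mathbb Z^d$ with $\|v\|^2\leq d/4$. Then
$$D\leq e^{d/4}\sum_{v\in\mathbb Z^d}e^{-\|v\|^2}=e^{d/4}\Bigl(\sum_{k\in\mathbb Z}e^{-k^2}\Bigr)^d\leq(2e^{1/4})^d.$$
Within each coset of $2\mathbb Z^d$, a point has at most $D-1$ other points at distance at most $\sqrt d$. So the points of $X$ in that coset can be coloured greedily with $D$ colours. Using different colours for different cosets takes at most $(4e^{1/4})^d\leq e^{2d}$ colours.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mid}]
Write $\Lambda=\Lambda(N,\eta)$, $\kappa=\log\frac{\log N}\eta$ and $u=(\log N/\kappa)^{1/3}$. Then $\kappa\geq\log2$ and
$$\Lambda=\kappa u^2,\qquad\log N=u\Lambda.$$
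If $u<4$, then $N\leq e^{4\Lambda}$, and we take $S=\{0,\dots,N-1\}$ with all colours distinct. Assume from now on that $u\geq4$. Then $\Lambda\geq16\log2>11$. Put
$$L=\lceil u\rceil,\qquad d=\Bigl\lceil\frac{\log_2N}L\Bigr\rceil,\qquad K=\log\frac{3L}\eta.$$
From $u\leq L\leq2u$ we get $\Lambda/2\leq d\leq2\Lambda$. We also get $3L\leq6u\leq\log N$, and so $1\leq K\leq\kappa$. Finally $4K\leq4\Lambda/u^2\leq d$, so Lemma \ref{scale} applies with these $K$ and $d$.

Since $2^{Ld}\geq N$, each integer $0\leq x<N$ has a vector $\bar x\in\{0,\dots,2^L-1\}^d$ of digits in base $2^L$. Let $X$ be the set of these vectors. For $j=1,\dots,L$ apply Lemma \ref{scale} to $X$ with $b=2^j\sqrt d$, obtaining a set $Y_j$ and a colouring $\chi_j$. Let $\chi_0$ be the colouring of $X$ from Lemma \ref{sep}. Define
$$S=\{x~:~\bar x\in Y_1\cap\dots\cap Y_L\},$$
and give $x\in S$ the colour $(\chi_0(\bar x),\chi_1(\bar x),\dots,\chi_L(\bar x))$. For every $x$ we have $\mathbb P(x\notin S)\leq3Le^{-K}=\eta$. The logarithm of the number of colours is at most
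$$2d+10L\sqrt{Kd}\leq4\Lambda+20u\sqrt{2\kappa\Lambda}=(4+20\sqrt2)\Lambda<33\Lambda.$$

It remains to check that the colouring is midpoint avoiding. Let $x,y\in S$ be distinct and of the same colour. Since $\bar x-\bar y\in2\mathbb Z^d$, the entries of $(\bar x+\bar y)/2$ are integers between $0$ and $2^L-1$. Therefore $z=(x+y)/2$ is an integer and $\bar z=(\bar x+\bar y)/2$. Moreover $\sqrt d<\|\bar x-\bar y\|\leq2^L\sqrt d$, so for some $1\leq j\leq L$ we have
$$2^{j-1}\sqrt d<\|\bar x-\bar y\|\leq2^j\sqrt d.$$
As $\chi_j(\bar x)=\chi_j(\bar y)$, Lemma \ref{scale} gives $\bar z\notin Y_j$. Hence $z\notin S$.
\end{proof}

\section{Books and Coverings}

Let $h(n,c)$ be the largest number $h$ with the following property: if a graph has $n$ vertices and at least $cn^2$ edges, and every edge is in a triangle, then some edge is in at least $h$ triangles. Erd\H os and Rothschild asked for the order of this function. It is linear in $n$ for $c>1/4$. For fixed $c<1/4$ the removal lemma shows that it tends to infinity, and Fox and Loh \cite{FL} answered a question of Erd\H os by proving $h(n,c)\leq n^{O(1/\log\log n)}$. We refer to their paper for the history.

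\bigskip

\noindent{\bf Example 2.} We use the standard passage from induced matchings to triangles, combined with a blow-up. Start with the graph in Example 1. Replace each vertex by $m$ copies and each edge by a complete bipartite graph. For each matching $M_{i,g}$ add a new vertex, joined to all copies of the vertices covered by $M_{i,g}$. The result is a tripartite graph with $(2m+q)N$ vertices and at least $m^2N|S|$ edges.

Because the matchings are induced, every triangle consists of a copy of an original edge together with the new vertex of the matching that contains this edge. Thus a copy of an original edge is in exactly one triangle, and an edge at a new vertex is in exactly $m$. A suitable choice of $m$ gives the following.

\begin{theorem}[Erd\H os--Rothschild Problem]\label{book}
There is an absolute constant $C$ such that for every $n\geq3$ and $0<\eta\leq1/2$ there is a graph with $n$ vertices and at least $(1-\eta)n^2/4$ edges in which every edge is in at least one and at most $\exp(C\Lambda(n,\eta))$ triangles. In particular, for every fixed $c<1/4$,
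$$h(n,c)\leq\exp\bigl(O((\log n)^{2/3}(\log\log n)^{1/3})\bigr).$$
\end{theorem}

\begin{proof}
Write $\Lambda=\Lambda(n,\eta)$. Whenever $n\leq\exp(O(\Lambda))$ the complete graph will do. So by (\ref{either}) we may assume that $1/\eta\leq e^\Lambda$. Let
$$q=\lfloor\exp(33\Lambda(n,\eta/2))\rfloor,\qquad m=\lceil8q/\eta\rceil=\exp(O(\Lambda)).$$
For the same reason we may assume that $n\geq32m/\eta$.

Let $N$ be the largest odd integer not exceeding $n/(2m+q)$, so that $3\leq N\leq n$. Theorem \ref{mid} gives a set $S\subseteq\{0,\dots,N-1\}$ with $|S|\geq(1-\eta/2)N$ and a midpoint avoiding colouring of it with at most $q$ colours. Take the graph of Example 2 and add isolated vertices until there are $n$. Every edge is in at least one and at most $m$ triangles. Since
$$mN\geq\frac n2\Bigl(1-\frac q{2m}\Bigr)-2m\geq\frac n2\Bigl(1-\frac\eta4\Bigr),$$
the number of edges is at least $(1-\eta/2)(1-\eta/4)^2n^2/4\geq(1-\eta)n^2/4$.
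\end{proof}

The second application concerns the shared multichannel problem of Birk, Linial and Meshulam \cite{BLM}. There one splits $K_{n,n}$ into $k$ graphs and partitions each of them into matchings that are induced in it. The aim is to use few matchings in total. In \cite{AMS} a total of $n^{1+\epsilon}$ is reached with $k$ exponential in $1/\epsilon$. The next theorem shows that $k=O(\epsilon^{-3})$ is enough.

\begin{theorem}[Covering Theorem]\label{cover}
There is an absolute constant $C$ such that for every $k\geq1$ and $n\geq n_0(k)$, the edges of $K_{n,n}$ can be partitioned into $k$ graphs, each of which is a union of at most $n^{1+Ck^{-1/3}}$ induced matchings.
\end{theorem}

\begin{proof}
Let $N\in\{n,n+1\}$ be odd and let $\eta=(2N)^{-1/k}$. For large $n$ we have $\eta\leq1/2$ and $\Lambda(N,\eta)=O(k^{-1/3}\log n)$. Take $k$ independent copies of the random set in Theorem \ref{mid}. A given residue is missed by all of them with probability at most $\eta^k=1/(2N)$. So with positive probability they cover $\mathbb Z_N$, and then the $k$ Cayley graphs of Example 1 cover $K_{N,N}$. Each of these is a union of at most $N\exp(33\Lambda(N,\eta))$ induced matchings. Keep every edge only in the first graph that contains it, and restrict to $n$ vertices on each side.
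\end{proof}

We do not know whether the exponent $2/3$ can be replaced by Behrend's $1/2$. An exponent below $1/2$ in Theorem \ref{main} would improve the exponent in the Ruzsa--Szemer\'edi construction itself. In Theorem \ref{mid} some positive exponent is necessary. Indeed, each colour class is free of nontrivial three term progressions, so by the theorem of Kelley and Meka \cite{KM} it has at most $N\exp(-(\log N)^c)$ elements when $N$ is large, where $c>0$ is an absolute constant.

\end{document}
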